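\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Ancient solutions of the Calabi flow on Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct nontrivial ancient solutions of the Calabi flow on every closed Riemann surface, and classify all ancient solutions with bounded Calabi energy. No symmetry is assumed. As a consequence we find all Robinson--Trautman vacuum spacetimes with spherical wave fronts and positive mass which exist for all retarded times and whose Bondi mass grows at most exponentially in the past.
\end{abstract}
\maketitle

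\section{Introduction}
Let $\Sigma$ be a closed Riemann surface with Euler characteristic $\chi$. For a conformal metric $g$ with Gauss curvature $K$, we denote the area and the {\it Calabi energy} by
$$
A=\int_\Sigma dA,\qquad E=\int_\Sigma K^2\,dA.
$$
The {\it Calabi flow} \cite{Ca} is the fourth order equation
\begin{equation}\label{flow}
\partial_tg=(\Delta K)\,g.
\end{equation}
It preserves $A$, decreases $E$, and is invariant under the scaling $g(t)\mapsto\lambda g(t/\lambda^2)$. A solution is {\it ancient} if it is defined for all $t\le0$.

On the sphere, (\ref{flow}) is also the Robinson--Trautman equation of general relativity \cite{RT,Tod}. If $g$ solves (\ref{flow}) with $A=4\pi$, $m>0$ and $\gamma(t)=g(t/6m)$, then
\begin{equation}\label{rt}
-\Big(K_\gamma+\frac r{6m}\Delta_\gamma K_\gamma-\frac{2m}r\Big)dt^2-2\,dt\,dr+r^2\gamma(t)
\end{equation}
is a vacuum metric, with retarded time $t$. Round metrics give the Schwarzschild solution. The other solutions describe outgoing gravitational waves.

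The forward behavior of (\ref{flow}) is well understood. Chru\'sciel \cite{Ch} proved that every solution exists for all positive time and converges to a metric of constant curvature. Other proofs were given by Chen \cite{C3} and Struwe \cite{St}. The backward problem is ill posed, and one may ask which solutions have an infinite past. For the Ricci flow on closed surfaces this was answered by Daskalopoulos, Hamilton and Sesum \cite{DHS}: the non-flat ancient solutions are the shrinking spheres and the King--Rosenau solutions. Ancient Yamabe flows made of several bubbles were constructed in \cite{DPS}. For (\ref{flow}) there is no maximum principle, and to our knowledge it was not known whether any non-stationary ancient solution exists.

We first show that there are many. By a {\it configuration} we mean a set $P=\{(p_1,\tau_1),\dots,(p_k,\tau_k)\}$, where the $p_i\in\Sigma$ are distinct, $\tau_i\in{\bf R}$, $k\ge1$, and $k\ge2$ if $\Sigma$ is the sphere. We call the case of two points on the sphere {\it exceptional}. In all other cases $\Sigma\setminus\{p_1,\dots,p_k\}$ has a complete conformal metric of curvature $-1$, with area form $dA_{\rm hyp}$. In the exceptional case we put $dA_{\rm hyp}=0$.

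\begin{theorem}\label{thm1}
To every configuration $P$ there corresponds a smooth solution $g_P(t)$, $t\in{\bf R}$, of (\ref{flow}) with area $2\pi(3k-\chi)$ and bounded energy, such that
$$
dA\rightharpoonup dA_{\rm hyp}+4\pi\sum_{i=1}^k\delta_{p_i}\qquad\mbox{as }t\to-\infty.
$$
Different configurations give different solutions.
\end{theorem}

In the distant past $g_P$ is modeled on a hyperbolic surface with $k$ bubbles attached along its cusps. The bubbles are not round, and the $i$-th one has conformal size $e^{3(t-\tau_i)/2}$. The precise characterization of $g_P$ is (\ref{close}) below. Our main result is that this list is complete.

\begin{theorem}\label{thm2}
Let $g(t)$ be an ancient solution of (\ref{flow}) on a closed Riemann surface, with bounded Calabi energy. Then either $g$ has constant curvature, or, after scaling, $g=g_P$ for a unique configuration $P$. In the second case
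$$
\lim_{t\to-\infty}A\cdot E(t)=4\pi^2(3k-\chi)^2.
$$
\end{theorem}

This covers in particular all ancient solutions with bounded curvature. We make no assertion about solutions with unbounded energy. On the sphere the case $k=2$ consists of a single solution, up to M\"obius maps, scaling and time translation. It is the only rotationally symmetric member of the list, and so plays the role of the King--Rosenau solution.

For the spacetimes (\ref{rt}) the energy bound has a physical meaning. Write $\gamma=e^{2u}g_0$, where $g_0$ is the unit round metric, and let ${\mathcal M}=\frac m{4\pi}\int e^{3u}dA_0$ be the Bondi mass.

\begin{theorem}\label{thm3}
A spacetime (\ref{rt}) is defined for all $t\in{\bf R}$ and satisfies ${\mathcal M}(t)\le Ce^{C|t|}$ for some $C$ if and only if it is Schwarzschild or comes from a rescaled $g_P$. In the second case
$$
\lim_{t\to-\infty}\frac{\log{\mathcal M}(t)}{|t|}=\frac{(3k-2)^2}{16m},\qquad k\ge2.
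$$
\end{theorem}

Our proofs use the theorem of Calabi and Chen \cite{CC} that the flow decreases the Mabuchi distance, and Darvas' estimate of that distance \cite{Da}. The approximate solutions are written with momentum profiles, as in the work of Sz\'ekelyhidi \cite{Sz} on ruled surfaces, where cusps form forward in time. Bubble trees of metrics with bounded energy and area, and extremal metrics with cusps, are due to Chen \cite{C1,C2} (see also \cite{WZ}). We include proofs of the versions that we need.

The main difficulty in Theorem \ref{thm2} is that the necks have conformal length of order $|t|$, so that the areas of the bubbles must be known up to $o(1/|t|)$. We control the curvature on a neck by an almost conserved quantity. For rotationally symmetric metrics it reduces to $\varphi'\varphi'''-\frac12(\varphi'')^2$, the expression by which Ni and Zhu \cite[Section 5]{NZ} compare the two ends of a solution of a fourth order ODE. We then prove an upper and a lower bound for $E(-\infty)-E(t)$ whose leading terms agree exactly.

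In Section 2 we collect some properties of the flow and prove Theorem \ref{thm1}. Section 3 contains the curvature estimates. The positions and sizes of the bubbles are found in Section 4, and the sharp energy estimates in Section 5. Theorems \ref{thm2} and \ref{thm3} are proved in Section 6. The letters $C$ and $c$ stand for positive constants which may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$.

\section{Basic properties and existence of ancient solutions}
Fix a conformal metric $g_0$ of constant curvature $K_0$ and area $A$, and write $g=e^{2u}g_0$. Balls and $\dist$ refer to $g_0$ unless we say otherwise. We have $K\,dA=(K_0-\Delta_0u)dA_0$, and along the flow
$$
u_t=\tfrac12\Delta K,\qquad \partial_t\,dA=\Delta K\,dA.
$$
The Green function of $\Delta_0$ is denoted by $G$. In a conformal coordinate, $G(z,z')-\frac1{2\pi}\log|z-z'|$ is smooth. If $g=e^{2v}|dw|^2$ locally, we put $\partial=\partial_w$ and $f=e^{-2v}\db K$. The vector field $f\partial_w$ is globally defined, and
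\begin{equation}\label{D}
D:=\int_\Sigma\big|\nabla^2K-\tfrac12(\Delta K)g\big|^2dA=8\int_\Sigma|\db f|^2dA.
\end{equation}

A path of conformal metrics of area $A$ has a {\it velocity} $\xi$, defined up to a constant by $\partial_t\,dA=\Delta\xi\,dA$. Its length is $\int\min_{c\in{\bf R}}\|\xi-c\|_{L^2(dA)}dt$, and the infimum of lengths is the Mabuchi distance $d$. Suppose $dA-dA'=\Delta_0\psi\,dA_0$. The linear path gives $d(g,g')\le C\sup|\psi|$. Conversely, by \cite[Theorem 3]{Da},
$$
\inf_{c\in{\bf R}}\big(\|\psi-c\|_{L^2(dA)}+\|\psi-c\|_{L^2(dA')}\big)\le C\,d(g,g').
$$
Hence $\int|\nabla\psi|^2\le C\,d(g,g')$, and for all Lipschitz functions $\eta$
\begin{equation}\label{dual}
\Big|\int\eta\,(dA-dA')\Big|\le C\,d(g,g')^{1/2}\|\nabla\eta\|_{L^2}.
\end{equation}
The next lemma is essentially contained in \cite{CC}.

\begin{lemma}\label{contr}
Along the flow $E'=-2D$, and the distance between two solutions is nonincreasing. If $\hat g(t)$ is a smooth path with velocity $\xi$, and $g$ is the solution with $g(t_0)=\hat g(t_0)$, then for $t_1\ge t_0$
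$$
d(g(t_1),\hat g(t_1))\le\int_{t_0}^{t_1}\|\xi-\hat K-1\|_{L^2(d\hat A)}\,dt.
$$
\end{lemma}
\begin{proof}
The flow has velocity $K$, and its linearization is $\xi_t=-\frac12\Delta^2\xi-K\Delta\xi$. For a solution of this equation, Bochner's formula gives
$$
\frac d{dt}\int\xi^2dA=\int\big(2K|\nabla\xi|^2-(\Delta\xi)^2\big)dA=-2\int\big|\nabla^2\xi-\tfrac12(\Delta\xi)g\big|^2dA.
$$
The choice $\xi=K$ gives the first claim. In general we see that the flow shortens paths. For the last claim, let $g^t$ be the value at time $t_1$ of the solution which equals $\hat g(t)$ at time $t$. The speed of the path $t\mapsto g^t$ is then at most the above integrand.
\end{proof}

\begin{lemma}\label{small}
Given $A$ and a bound on $E$, there is $a_0\in(0,A)$ with the following property. Suppose that a coordinate disc $|z-z_0|<2r$ has $g$-area at most $a_0$, and write $g=e^{2v}|d\zeta|^2$, $\zeta=(z-z_0)/r$. Then $v\le C$ and $\|v-v(0)\|_{H^2}\le C$ on $|\zeta|<1$. If in addition $v(0)$ is bounded below, then $\|K\|_{H^2}\le C(1+\sqrt D)$ on $|\zeta|<\frac12$.
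\end{lemma}
\begin{proof}
Write $v=v_1+v_2$, where $v_1$ is the logarithmic potential of the restriction of $K\,dA$ to the disc. Since $\int_\Sigma|K|dA\le C$, Green's formula bounds $\nabla v_2$ on $|\zeta|<\frac32$. On the disc $\int|K|dA\le(a_0E)^{1/2}$ is small, so $e^{|v_1|}$ is bounded in $L^6$ by the Brezis--Merle inequality \cite{BM}. The area bound and Jensen's inequality give $v_2\le C$. Thus $\Delta v=-(Ke^v)e^v$ is bounded in $L^{3/2}$. On a smaller disc $v_1$ is therefore bounded, and $\Delta v$ is bounded in $L^2$. The last claim is the interior estimate for the elliptic equation $\db^2K-2\db v\,\db K=e^{2v}\db f$, whose coefficient $\db v$ is bounded in $L^4$.
\end{proof}

A rotationally symmetric metric can be written as
$$
\varphi(x)(ds^2+d\theta^2),\qquad dx=\varphi\,ds,\qquad dA=dx\,d\theta,\qquad K=-\tfrac12\varphi''.
$$
The profile $\varphi=x^2$, $x<0$, is a hyperbolic cusp. By the {\it bubble} we mean the metric on ${\bf C}$ given by
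$$
\varphi=x^2-\tfrac12x^3,\qquad K=-1+\tfrac32x,\qquad 0<x\le2.
$$
It has a cusp at $x=0$ and is smooth at its {\it tip} $x=2$. Its area and energy are $4\pi$, and its total curvature is $2\pi$.

Fix a smooth even function $\eta_0\ge0$, supported in $(-\frac14,\frac14)$ and equal to $1$ near $0$. Fix also a smooth nondecreasing function $\beta$, with $\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[1,\infty)$. For small $\eps>0$ let
$$
\varphi_\eps(x)=x^2-\tfrac12x^3\beta(x/\eps)+\eps^2\eta_0(x),\qquad -\tfrac14\le x\le2.
$$
Let $P$ be a configuration, $\tau_*=\min\tau_i$, and $t\le\tau_*-C_0$, where $C_0$ is a large absolute constant. We define a smooth metric $\hat g_P(t)$ of area $2\pi(3k-\chi)$ as follows.

If $P$ is not exceptional, there are coordinates $z_i=e^{-s-i\theta}$ about the $p_i$ in which the hyperbolic metric is $s^{-2}(ds^2+d\theta^2)$. The discs $s\ge4$ are embedded and disjoint, by the collar lemma for cusps. Outside them we keep the hyperbolic metric. In the $i$-th disc we use the profile $\varphi_\eps$ with $s(-\frac14)=4$, and determine $\eps$ by
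$$
s(\tfrac14)=\tfrac32(\tau_i-t).
$$
If $P$ is exceptional, we take a M\"obius coordinate $z_1=1/z_2=e^{-s-i\theta}$ with $z_i(p_i)=0$, such that $|z_1|=1$ is the circle equidistant from $p_1$ and $p_2$. We use the profile $\varphi_\eps(|x|)$ on $[-2,2]$, with $s(\frac14)=\frac32(\tau_1-t)$ and $s(-\frac14)=-\frac32(\tau_2-t)$.

The integral $\int_{-1/4}^{1/4}dx/\varphi$ is decreasing in $\eps$ and comparable to $1/\eps$. So $\eps$ is well defined, and $\eps\le C/(\tau_*-t)$. Put $\rho_i=e^{3(t-\tau_i)/2}$. In the coordinate $z_i/\rho_i$, the metric $\hat g_P(t)$ equals a fixed cap of the bubble on the unit disc, and it converges locally uniformly to the bubble as $\tau_*-t\to\infty$. Moreover,
\begin{equation}\label{dens}
\hat g_P(t)\le C\rho_i^{-2}|dz_i|^2\qquad\mbox{on }|z_i|\le e^{-4}.
\end{equation}

\begin{lemma}\label{approx}
The curvature of $\hat g_P(t)$ is bounded, and its velocity can be chosen so that $\|\xi-\hat K-1\|_{L^2(d\hat A)}\le C(\tau_*-t)^{-3/2}$, where $C$ depends only on $k$.
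\end{lemma}
\begin{proof}
Let $P$ be non-exceptional. Outside the discs we take $\xi=0=\hat K+1$. In a disc,
\begin{equation}\label{Khat}
\hat K+1=\tfrac32x_++O(\eps){\bf 1}_{[0,\eps]}+O(\eps^2).
\end{equation}
Write $\partial_t(1/\varphi_\eps)=-\frac32\omega(x)$. Then $\omega$ is a probability density proportional to $\varphi_\eps^{-2}\partial_\eps\varphi_\eps$. Therefore
$$
\omega\le C\eps^3(x^2+\eps^2)^{-2},\qquad|\omega(x)-\omega(-x)|\le C\eps^3(x^2+\eps^2)^{-3/2},
$$
and $\int x\,\omega\,dx=O(\eps^2)$. Let $\xi=\frac32\int(x-x')_+\omega(x')dx'$. Then $\xi_x=-\partial_ts$ at fixed $x$. At fixed $s$ this gives $\partial_tx=\xi_s$ and $\partial_t\varphi=\xi_{ss}$, so $\xi$ is a velocity. The bounds on $\omega$ give
$$
|\xi-\tfrac32x_+|\le C\eps^2+C\eps^3(x^2+\eps^2)^{-1}.
$$
This error and the one in (\ref{Khat}) are $O(\eps^{3/2})$ in $L^2(dx)$. The exceptional case is the same, with $|x|$ in place of $x_+$, $\partial_t(1/\varphi)=-3\omega$ and $\xi=\frac32\int|x-x'|\omega(x')dx'$.
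\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Start the flow from $\hat g_P(t_0)$ at time $t_0$, and let $t_0\to-\infty$. These solutions exist for all later times by \cite{Ch}, and their energies are uniformly bounded. By Lemmas \ref{contr} and \ref{approx}, their distance from $\hat g_P(t)$ is at most $C(\tau_*-t)^{-1/2}$.

Fix a compact interval of times $t\le\tau_*-C_0$. By (\ref{dual}) with a logarithmic cutoff, all sufficiently small balls have area at most $a_0$. Lemma \ref{small} and the area constraint bound $u$ in $H^2$. Since $\int D\,dt\le C$, Lemma \ref{small} also bounds $\nabla^4u$ and $u_t$ in $L^2$ of space and time. Thus $u$ is uniformly H\"older continuous, and parabolic $L^p$ and Schauder estimates bound all its derivatives in the interior of the interval. A subsequence converges to an ancient solution $g_P$ with bounded energy, which extends to all $t\in{\bf R}$, and
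\begin{equation}\label{close}
d(g_P(t),\hat g_P(t))\le C(\tau_*-t)^{-1/2},\qquad t\le\tau_*-C_0.
\end{equation}
By Lemma \ref{contr}, $g_P$ is the only solution whose distance from $\hat g_P(t)$ tends to zero as $t\to-\infty$.

By (\ref{dual}), $dA$ has the same weak limit as $d\hat A$, which is the stated one. It determines the points $p_i$. Finally, apply (\ref{dual}) to fixed cutoff functions of $e^{-3t/2}z_i$. We see that in this coordinate $dA$ converges to the area form of a bubble, whose scale determines $\tau_i$.
\end{proof}

\section{$L^\infty$ estimates of the curvature}
In this section there is no flow. We consider a sequence $g=g_n$ of conformal metrics with area $A$ and bounded energy, and numbers $T=T_n\ge1$ such that
\begin{equation}\label{T}
\Big|\int\eta\,(dA-dA_0)\Big|\le T^{1/2}\|\nabla\eta\|_{L^2}\qquad\mbox{for all }\eta.
\end{equation}
We pass to subsequences freely, and constants may depend on the sequence. On a cylinder with coordinate $w=s+i\theta$ we write $\av{\cdot}$ for the mean in $\theta$ and $\|\cdot\|$ for the $L^2$ norm in $\theta$. We also put
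$$
g=e^{2v}|dw|^2,\qquad h=\av v,\qquad\ell=e^h,\qquad\mbox{so that}\quad h''=-\av{Ke^{2v}}.
$$

\begin{lemma}\label{tree}
There are finitely many punctured closed Riemann surfaces $S_\alpha$, called pieces, whose compact parts are conformally embedded in $\Sigma$ for large $n$, with the following properties.

(i) One piece is $\Sigma$ with punctures, embedded by the identity. The others have genus zero and are embedded by affine maps in local coordinates. If $\Sigma$ is the sphere, these maps are followed by a M\"obius map depending on $n$.

(ii) On each piece the conformal factor of $g_n$ converges weakly in $H^2_{\rm loc}$. The limit metric satisfies $h'\to0$ at every puncture.

(iii) The complement of fixed large compact parts of the pieces consists of separating cylinders $[s_-,s_+]\times S^1$, called necks. Their lengths $L$ tend to infinity, and $L\le CT$. On them $e^v\asymp\ell\le C$ and $|h'|\le\frac14$.
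\end{lemma}
\begin{proof}
Let $r(z)$ be the radius of the ball about $z$ which has $g$-area $a_0$. Choose points $z_1,z_2,\dots$ in turn, each minimizing $r$ among those $z$ for which $B(z,2r(z))$ misses the previous balls $B(z_i,2r(z_i))$. This stops after at most $A/a_0$ steps, and then
$$
\sigma(z):=\min_i\big(\dist(z,z_i)+r(z_i)\big)\le5r(z).
$$
So Lemma \ref{small} applies on a disc of radius $c\,\sigma(z)$ about each $z$.

We may assume that the $z_i$ converge, and that all ratios of the numbers $1$, $r(z_i)$, $\dist(z_i,z_l)$ converge in $[0,\infty]$. The first piece is $\Sigma$, punctured at the limits of those $z_i$ with $r(z_i)\to0$. For each $i$ and each scale $\lambda\to0$ among $r(z_i)$ and $\dist(z_i,z_l)$, we take the plane with coordinate $(z-z_i)/\lambda$, punctured at the limits of those $z_l$ with $r(z_l)/\lambda\to0$. Two such planes are identified when their coordinates differ by a bounded family in the affine group. On compact parts of a piece, $\sigma$ is comparable to its scale. The rest of $\Sigma$ consists of annuli on which $\sigma\asymp|z-z_i|$. These are the necks, and Lemma \ref{small} gives $e^v\asymp\ell\le C$ on them.

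On each piece $v$ is locally bounded above, and it converges weakly in $H^2_{\rm loc}$ after subtraction of constants. Call the piece {\it thick} if these constants are bounded. A piece which contains one of the balls $B(z_i,r(z_i))$ is thick. Every other piece has negative Euler characteristic, except possibly the first one when $\Sigma$ is the sphere. In that case we begin by pulling back $g$ by a M\"obius map which dilates $B(z_1,r(z_1))$ to a hemisphere. By the minimality of $r(z_1)$ no area concentrates on this closed hemisphere, so the first piece is thick when the construction is repeated.

On an interval of a neck where $h$ is monotone, the Cauchy--Schwarz inequality gives
\begin{equation}\label{slope}
\operatorname{osc}|h'|^{3/2}\le C\int|h'|^{1/2}\ell\,\|Ke^v\|\,ds\le C\max\ell.
\end{equation}
Fix a small $\delta_0>0$. By the area bound, the set $\ell\ge\delta_0$ is covered by boundedly many unit intervals. We add as further thick pieces the cylinders centered at those which move away from both ends. Then $\ell\le\delta_0$ on the necks.

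At each puncture, the limit function $h$ has a limiting outward slope, since $h''$ is integrable. Suppose that some slope is negative. Then $\ell\to0$ at that puncture, and by (\ref{slope}) the slope stays below a negative constant along the whole neck. So the ratio of $e^v$ on the next piece to $e^v$ on the present one tends to zero, and the next piece is not thick. On a piece which is not thick the total curvature tends to zero. By the Gauss--Bonnet formula its slopes add up to its Euler characteristic, so one of them is negative. We could continue in this way indefinitely without meeting a piece twice, which is impossible.

Hence no slope is negative and all pieces are thick. Positive slopes are excluded by the area bound. This proves (ii). If $\delta_0$ is small and the compact parts are large, (\ref{slope}) also gives $|h'|\le\frac14$.

Finally, each neck has a subcylinder of length $L/4$ whose union with one of its two sides has $g_0$-area tending to zero. This is clear for annuli in a coordinate disc. On the sphere it holds because, for any round metric, there is $s_0$ such that $\{|s-s_0|>R\}$ has area $O(e^{-2R})$. Let $\eta$ be $1$ on that side, $0$ on the other, and linear in between. Each side contains a thick piece, so (\ref{T}) gives $c\le(T/L)^{1/2}$.
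\end{proof}

On a neck, let $\delta(s)=\min(s-s_-,s_+-s)$, $\Lambda=1+\sup|K|$, and
$$
\overline K=\av K,\qquad F=\operatorname{Re}\av f,\qquad b=\ell\,\|f-\av f\|,\qquad H=\operatorname{Re}\av{K^2+8f\,\partial v}.
$$
For a rotationally symmetric metric, $-2H=\varphi'\varphi'''-\frac12(\varphi'')^2$.

\begin{lemma}\label{neck}
On each neck we have
\begin{gather}
b\le Ce^{-\delta/2}+C\sqrt D,\qquad\|\partial v-\av{\partial v}\|\le C\ell,\qquad|h'|\le C\sqrt\Lambda\,\ell,\label{n1}\\
\overline K'=2\av{e^{2v}}F+O(\ell b),\qquad|K-\overline K|\le C\ell b,\label{n2}\\
H=\overline K^2+4h'F+O(b+b^2),\qquad\operatorname{osc}H\le C(\Lambda LD)^{1/2}.\label{n3}
\end{gather}
\end{lemma}
\begin{proof}
The Fourier coefficients of a function $\phi$ satisfy $\phi_\nu'-\nu\phi_\nu=2(\db\phi)_\nu$. We integrate from $s_+$ if $\nu>0$ and from $s_-$ if $\nu<0$, and obtain
$$
\|\phi-\av\phi\|(s)\le e^{-\delta(s)}\big(\|\phi\|(s_-)+\|\phi\|(s_+)\big)+2\int e^{-|s-s'|}\|\db\phi\|(s')\,ds'.
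$$
We have $\ell(s)\le e^{|s-s'|/4}\ell(s')$. At the ends $\ell\asymp1$, $\|\partial v\|\le C$ and $\|f\|\le C(1+\sqrt D)$, by Lemma \ref{small}. The choice $\phi=f$ and (\ref{D}) give the first bound in (\ref{n1}). The choice $\phi=\partial v$ gives the second, because $\db\partial v=-\frac14Ke^{2v}$ and $E\le C$. For the third, note that $|(h'^2)'|\le C\Lambda|(\ell^2)'|$. We integrate this from $s$ in the direction of decreasing $\ell$, until $h'=0$ or an end is reached.

Since $K_s+iK_\theta=2e^{2v}f$, taking means gives the first formula in (\ref{n2}), and also $\operatorname{Im}\av f=O(b/\ell)$. Hence $\|K_\theta\|\le C\ell b$, which gives the second. The first formula in (\ref{n3}) follows, as $\av{\partial v}=h'/2$. Finally,
$$
\db(K^2+8f\,\partial v)=2Ke^{2v}f-2Ke^{2v}f+8\,\partial v\,\db f=8\,\partial v\,\db f.
$$
Therefore $\int|H'|ds\le C\sqrt\Lambda\int\ell\,\|\db f\|ds\le C(\Lambda LD)^{1/2}$.
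\end{proof}

\begin{proposition}\label{sup}
We have $\sup_\Sigma|K|\le C(1+TD)^{1/2}$.
\end{proposition}
\begin{proof}
Outside the necks this follows from Lemma \ref{small}, which also gives $|H|\le C(1+D)$ at the ends of a neck. At an interior extremum of $\overline K$ we have $F=O(b/\ell)$ by (\ref{n2}). Thus, at such a point,
\begin{equation}\label{ext}
\overline K^2=H+O(\sqrt\Lambda\,b+b^2).
\end{equation}
It follows that $\Lambda^2\le C(1+D)+C(\Lambda LD)^{1/2}+C\sqrt\Lambda(1+\sqrt D)$, and so $\Lambda^2\le C(1+LD)$.
\end{proof}

The following classification is due to Chen \cite{C2}.

\begin{lemma}\label{pieces}
Suppose $D\to0$. Then the limit metric on each piece either has constant curvature or is a multiple of the bubble. Its total curvature is $2\pi\chi(S_\alpha)$, and $K$ has a negative limit at each puncture.
\end{lemma}
\begin{proof}
The total curvature is given by the Gauss--Bonnet formula, since $h'\to0$. By Lemma \ref{small}, $K$ converges weakly in $H^2_{\rm loc}$. In the limit $\db f=0$, and the metric is smooth by elliptic regularity. Near a puncture, (\ref{n1}) gives $\|f-\av f\|\le Ce^{\delta/4}$, so the holomorphic function $f$ is bounded. Thus $f\partial_w$ extends holomorphically and vanishes at the punctures.

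If $K$ is a constant $\ge0$ and there is a puncture, then $h$ is concave there and $h'\to0$. This makes the area infinite, which is impossible.

If $K$ is not constant, $f\partial_w$ is a nonzero holomorphic field. It vanishes at a puncture or at a critical point of $K$, so the piece has genus zero. The rotated gradient of $K$ is a Killing field. It generates M\"obius maps which preserve a finite measure without atoms, hence rotations. So $K$ is affine in $x$, and $\varphi$ is a cubic on a bounded interval. At a smooth end $\varphi=0$ and $|\varphi'|=2$. At a puncture $\varphi=0$ and $\varphi'=2h'=0$. Two smooth ends would make $\varphi$ quadratic, and two punctures would make it zero. One end of each kind gives a multiple of the bubble.
\end{proof}

\begin{proposition}\label{struct}
Suppose that $TD\to0$ and that there is at least one neck. Then there are $\kappa>0$ and $k\ge1$ such that $k$ of the limit metrics are $\kappa^{-1}$ times the bubble, the others have curvature $-\kappa$, and
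\begin{equation}\label{quant}
\kappa A=2\pi(3k-\chi),\qquad E\to\kappa^2A.
\end{equation}
If $\kappa=1$, the following holds on each neck.

(a) $K\to-1$ and $e^v/\ell\to1$ uniformly as $n,\delta\to\infty$, and $\ell\le C/(1+\delta)$.

(b) Where $\delta$ is large, $h$ is convex. It has a minimum, called the waist, at which $\delta=(\frac12+o(1))L$ and $\ell=\ell_*=(\pi+o(1))/L$.

(c) The neck contributes at least $(2j^2-o(1))\ell_*^3$ to $D$, where $j$ is $\frac32$ times the number of bubbles adjacent to it.
\end{proposition}
\begin{proof}
By Proposition \ref{sup}, $\Lambda\le C$. We work on the part $\delta\ge R$ of a neck, and let $o(1)$ refer to $n\to\infty$ followed by $R\to\infty$. On this part $b=o(1)$. Let $-\kappa_\pm<0$ be the limits of $K$ at the two punctures. At the two ends $\overline K=-\kappa_\pm+o(1)$ and $H=\kappa_\pm^2+o(1)$. By (\ref{n3}), $\kappa_+=\kappa_-=:\kappa$, and
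\begin{equation}\label{int}
\overline K^2+4h'F=\kappa^2+o(1).
\end{equation}
By (\ref{ext}), every interior extreme value of $\overline K$ is $\pm\kappa+o(1)$.

Suppose that the positive sign occurs, and let $(s_1,s_2)$ be a component of $\{\overline K>\kappa/2\}$. From (\ref{int}), (\ref{n1}) and (\ref{n2}) we get $F(s_1)\ge c/\ell(s_1)$ and $F(s_2)\le-c/\ell(s_2)$. On this interval $h$ is concave, so the minimum of $\ell$ is taken at an end point. Hence
$$
\frac c{\min\ell}\le F(s_1)-F(s_2)\le2\int_{s_1}^{s_2}|\av{\db f}|\,ds\le\frac{C(LD)^{1/2}}{\min\ell},
$$
a contradiction. Thus $K=-\kappa+o(1)$. Since $\Sigma$ is connected, $\kappa$ is the same for all necks.

Scale so that $\kappa=1$. Then $h$ is convex, and $\ell=o(1)$. By (\ref{n1}), $v-h=O(\ell)$, and so $h''=(1+o(1))\ell^2$. Since $h$ decreases into the neck at both ends, it has an interior minimum $\log\ell_*$, and
$$
h'^2=(1+o(1))(\ell^2-\ell_*^2).
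$$
Integration of $ds=d\ell/(\ell h')$ on each side of the waist gives (a), (b) and $\int\av{e^{-2v}}ds=(\pi+o(1))/(2\ell_*^3)$. In particular the necks carry no area in the limit. The bubbles have total area $4\pi k$. The Euler characteristics of the other pieces add up to $\chi-k$, so their total area is $2\pi(k-\chi)$. This gives (\ref{quant}).

On the cusp of a hyperbolic piece $F=0$. On that of a bubble $F=\frac12K_x=\frac34$, if $s$ increases towards the tip. So $F$ changes by $\frac j2+o(1)$ along the neck, and
$$
\frac j4-o(1)\le\int|\av{\db f}|ds\le\Big(\int\av{e^{2v}|\db f|^2}ds\Big)^{1/2}\Big(\int\av{e^{-2v}}ds\Big)^{1/2}.
$$
By (\ref{D}), the contribution to $D$ is $16\pi$ times the first integral on the right. This proves (c).
\end{proof}

\section{Exponential concentration of the bubbles}
From now on $g(t)$ is an ancient solution with bounded energy and nonconstant curvature. Let $E_\infty=\lim_{t\to-\infty}E(t)$. The speed of the flow is at most $\sqrt{E_\infty}$, so
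\begin{equation}\label{lip}
d(g(t),g(t'))\le C|t-t'|.
\end{equation}
By (\ref{dual}), condition (\ref{T}) holds with $T=C|t|$ for $t\le-1$. Proposition \ref{sup} applies to a subsequence of every sequence of times. Hence $\sup|K|\le C(1+|t|D)^{1/2}$ for all $t\le-1$.

Since $\int D\,dt<\infty$, we have $\int_t^0|t'|D\,dt'=o(t)$. So we can choose $\vartheta(t)\to0$, with $\vartheta\ge1/|t|$, so slowly that the set
$$
I=\{t\le-1:\ |t|D(t)\le\vartheta(t)\}
$$
has density one at $-\infty$. Then
\begin{equation}\label{bad}
\int_{[t,0]\setminus I}\sup_\Sigma|K|\,dt'=o(t).
\end{equation}
Unless we say otherwise, limits are now taken as $t\to-\infty$ in $I$. It is enough to verify them along sequences for which Lemma \ref{tree} holds. Such a sequence has a neck, since otherwise $E_\infty$ would be the energy of a metric of constant curvature. So Proposition \ref{struct} applies. By (\ref{quant}), $\kappa$ and $k$ do not depend on the sequence. We scale so that $\kappa=1$. Then
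$$
E_\infty=A=6\pi k-2\pi\chi.
$$

Choose $\Psi$ with $dA=(1+\Delta_0\Psi)dA_0$ and $\Psi_t=K+1$, and let $y=\Psi/t$. For $t\in I$ we have $-o(1)\le K+1\le3+o(1)$. Together with (\ref{bad}) and (\ref{T}), this gives
\begin{equation}\label{y}
-o(1)\le y\le3+o(1),\qquad\int|\nabla y|^2\le C/|t|.
\end{equation}

\begin{lemma}\label{depth}
In measure, $y\to3$ on each bubble and $y\to0$ on each hyperbolic piece. Moreover $\int u\,dA_0=o(t)$ and $\int\Psi\,dA_0=o(t)$.
\end{lemma}
\begin{proof}
Integration by parts gives
\begin{equation}\label{ent}
\frac d{dt}\int u\,dA=K_0\int K\,dA_0-E
\end{equation}
and $\int\Psi K\,dA=K_0\int\Psi\,dA_0-\int u\,(dA-dA_0)$. Hence the derivative of $\int\Psi K\,dA-\int u\,dA_0$ is $2\pi\chi+E$, which tends to $6\pi k$. Also, the derivative of $\int\Psi(dA+dA_0)$ is $2\int(K+1)dA=12\pi k$. Therefore
\begin{equation}\label{two}
\int yK\,dA-\frac1t\int u\,dA_0\to6\pi k,\qquad\int y\,(dA+dA_0)\to12\pi k.
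\end{equation}
By (\ref{y}) we may assume that on each piece $y$ converges in measure to a constant $y_\alpha\in[0,3]$. Jensen's inequality gives $\int u\,dA_0\le0$. So the first relation in (\ref{two}) implies
$$
\sum_\alpha y_\alpha\chi(S_\alpha)\ge3k.
$$
The $k$ bubbles have Euler characteristic $1$, and the other pieces have negative Euler characteristic. This forces the stated values of $y_\alpha$. The remaining claims now follow from (\ref{two}).
\end{proof}

For $t\in I$ choose points $p_1(t),\dots,p_k(t)$ at which $K\to2$, and whose mutual $g(t)$-distances tend to infinity. They converge to the tips of the bubbles. Let $r_i=e^{-u(p_i(t),t)}$.

\begin{proposition}\label{points}
After relabeling, the points $p_i(t)$ converge to distinct points $p_i\in\Sigma$, and $\log r_i=\frac32t+o(t)$. Either $\Sigma$ is the sphere, $k=2$ and there is one neck, or there are one hyperbolic piece and $k$ necks. Each neck has length $(j+o(1))|t|$, where $j=3$ in the first case and $j=\frac32$ in the second.
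\end{proposition}
\begin{proof}
We first check that on compact parts of each bubble $g_0$ is asymptotically a small constant multiple of the Euclidean metric. This is clear unless $\Sigma$ is the sphere. In that case, in the coordinate $\zeta$ of the bubble, $g_0$ is a fixed multiple of
$$
\lambda^2(\lambda^2+|\zeta-\zeta_0|^2)^{-2}|d\zeta|^2,
$$
and we must show that $\lambda+|\zeta_0|\to\infty$. Suppose not. The disc $|\zeta-\zeta_0|<\lambda$ has half of the $g_0$-area, and on it $u=\log\lambda+O(1)$. By Green's formula, $u$ minus its mean is bounded in $L^1(dA_0)$. So $\log\lambda=o(t)$, by Lemma \ref{depth}. The means of $y$ over this disc and over the unit disc differ by at most $C(1+|\log\lambda|)^{1/2}\|\nabla y\|_{L^2}=o(1)$. But by Lemma \ref{depth} they tend to $0$ and to $3$, a contradiction.

Thus $r_i\to0$. If $z$ is a local coordinate with $g_0=|dz|^2$ at $p_i(t)$, then $g(t)$ converges to the bubble in the coordinate $\zeta=(z-p_i(t))/r_i$. Green's formula and Lemma \ref{depth} give, uniformly in $z$,
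\begin{equation}\label{green}
\begin{aligned}
\Psi(z)&=\frac1{2\pi}\int\log\dist(z,\cdot)\,dA+o(t),\\
-u(z)&=\frac1{2\pi}\int\log\dist(z,\cdot)\,K\,dA+o(t).
\end{aligned}
\end{equation}
Green's formula also shows that $\Psi$ has bounded oscillation on compact parts of a bubble. Hence $\Psi(p_i(t))=3t+o(t)$, and (\ref{green}) gives $\log r_i=O(t)$.

We now evaluate (\ref{green}) at $z=p_i(t)$. The necks contribute $o(t)$, since they carry no area in the limit and the logarithm is $O(t)$ on them. On compact parts of a hyperbolic piece, (\ref{green}) gives $\Psi\le\log\dist(\cdot,p_i(t))+o(t)$. So $t^{-1}\log\dist(\cdot,p_i(t))\to0$ there, boundedly and in measure, and these pieces also contribute $o(t)$. Put $X_i=\sum_{l\ne i}\log\dist(p_i(t),p_l(t))$. We are left with
$$
3t=2\log r_i+2X_i+o(t),\qquad\log r_i=\log r_i+X_i+o(t).
$$
Therefore
\begin{equation}\label{sep}
\log r_i=\tfrac32t+o(t),\qquad\log\dist(p_i(t),p_l(t))=o(t)\quad(l\ne i).
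\end{equation}

Let $t,t'\in I$ with $(1+c_1)t\le t'\le t$, where $c_1>0$ is small and fixed. Apply (\ref{dual}) and (\ref{lip}) to the logarithmic cutoff between the radii $e^t$ and $e^{t/2}$ about $p_i(t)$. We find that the ball $B(p_i(t),e^{t/2})$ has $g(t')$-area at least $4\pi-C\sqrt{c_1}-o(1)\ge2\pi$. By (\ref{green}), $y(\cdot,t')\ge\frac14$ on this ball. By Lemma \ref{depth} it must then meet a compact part of a bubble of $g(t')$. So some $p_l(t')$ lies within $2e^{t/2}$ of $p_i(t)$, and by (\ref{sep}) this correspondence is a bijection. Since $I$ has density one, we can iterate along a geometrically growing sequence of times. Thus $\dist(p_i(t),p_i)\le Ce^{t/2}$ for some points $p_i$, which are distinct by (\ref{sep}).

A hyperbolic piece of genus zero has at least three punctures. If $\Sigma$ is not the sphere, two of them would lead to bubbles over the same point of $\Sigma$. So the first piece is the only hyperbolic one. If $\Sigma$ is the sphere, three punctures lead to bubbles over three distinct points. The M\"obius maps which embed the piece are then bounded, so there is at most one such piece, and none exactly when $k=2$. The lengths of the necks are therefore $-\log r_i+O(1)$, or $-\log(r_1r_2)+O(1)$ in the exceptional case.
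\end{proof}

From this description and Lemma \ref{tree} we also obtain
\begin{equation}\label{maxu}
\sup_\Sigma u=\tfrac32|t|+o(t).
\end{equation}

\section{Sharp estimates of the energy}
In this section $\eps=\pi/(j|t|)$, so that $\ell_*=(1+o(1))\eps$ at every waist. The number of necks is $3k/(2j)$. Proposition \ref{struct}(c) therefore gives
$$
D(t)\ge(3\pi k-o(1))\frac{\eps^2}{|t|}.
$$
This holds also for $t\notin I$, where $D\ge t^{-2}$. Integrating $E'=-2D$, we obtain
\begin{equation}\label{lower}
E_\infty-E(t)\ge(3\pi k-o(1))\eps^2.
\end{equation}

For the opposite bound we use the method of interior parallels. Closely related isoperimetric inequalities were proved by Topping \cite{To}.

\begin{lemma}\label{disc}
Let $\Omega$ be a smooth Riemannian disc with area $2\pi a$, boundary length $l_0$ and total curvature $2\pi$. Let $\rho$ be the distance to $\partial\Omega$, let $x(z)$ be $\frac1{2\pi}$ times the area of $\{\rho\le\rho(z)\}$, and put $K_*=\frac2a(\frac{3x}a-1)$. Then
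$$
\int_\Omega(K+1)^2dA\ge12\pi+\frac{2\pi(a-2)^2}a+\int_\Omega(K-K_*)^2dA-\frac{3l_0^2}{\pi a^2}.
$$
\end{lemma}
\begin{proof}
Let $l(r)$ be the length of $\{\rho=r\}$. By the theorem of Fiala and Hartman (\cite{Fi,Ha}, see also \cite[Chapter 4]{SST}), $l$ agrees almost everywhere on $(0,\max\rho)$ with a function of bounded variation, $l(0+)=l_0$, and in the sense of distributions
$$
l'(r)\le\int_{\{\rho>r\}}K\,dA-2\pi.
$$
By the coarea formula,
$$
\int_\Omega Kx\,dA=\frac1{2\pi}\int l(r)\int_{\{\rho>r\}}K\,dA\,dr\ge2\pi a-\frac{l_0^2}{4\pi}.
$$
Hence $\int KK_*\,dA\ge8\pi/a-3l_0^2/(2\pi a^2)$. The function $x$ pushes $dA$ forward to $2\pi\,dx$ on $[0,a]$, so $\int K_*^2dA=8\pi/a$. It follows that
$$
\int_\Omega K^2dA\ge\frac{8\pi}a+\int_\Omega(K-K_*)^2dA-\frac{3l_0^2}{\pi a^2}.
$$
It remains to add $\int_\Omega(2K+1)dA=4\pi+2\pi a$.
\end{proof}

Let $W(\zeta)=(1+|\zeta|)^{-2}\log^{-3}(2+|\zeta|)$.

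\begin{proposition}\label{sharp}
For $t\in I$ we can write $K+1=q_0+q_1+\dots+q_k$, where $\|q_0\|_{L^2(dA)}=o(1/t)$, and for $i\ge1$ the following holds in the coordinate $\zeta=(z-p_i(t))/r_i$. The measure $q_i\,dA$ is supported in $|\zeta|\le e^{|t|}$, has density between $0$ and $CW$, and has mass $6\pi+o(1/t)$. It converges in $L^1_{\rm loc}$ to the measure $(K+1)dA$ of the bubble.
\end{proposition}
\begin{proof}
Cut $\Sigma$ along the waists. Let $\Omega_i$ be the disc containing $p_i(t)$, and let $\Omega_0$ be the rest, which is empty in the exceptional case. Since $h'=0$ at a waist, $\Omega_i$ has total curvature exactly $2\pi$. Its area is $2\pi a_i$ with $a_i\to2$, and its boundary has length $(2\pi+o(1))\eps$. We have
$$
\int_\Sigma(K+1)^2dA=E+4\pi\chi+A=12\pi k-(E_\infty-E).
$$
Thus Lemma \ref{disc} gives
$$
\int_{\Omega_0}(K+1)^2dA+\sum_{i=1}^k\Big(\frac{2\pi(a_i-2)^2}{a_i}+\int_{\Omega_i}(K-K_*)^2dA\Big)\le(3\pi k+o(1))\eps^2-(E_\infty-E).
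$$
By (\ref{lower}) the right side is at most $o(t^{-2})$. So $a_i=2+o(1/t)$. Moreover, up to an error $o(1/t)$ in $L^2(dA)$, the function $K+1$ equals $0$ on $\Omega_0$ and $\frac32x$ on $\Omega_i$. The integral of $\frac32x$ over $\Omega_i$ is $\frac32\pi a_i^2=6\pi+o(1/t)$.

On the half neck contained in $\Omega_i$, let $\sigma=\log|\zeta|+O(1)$ be the distance in $s$ from the end next to the bubble. Here $e^v\asymp\ell\le C/(1+\sigma)$, and $\ell$ decreases in $\sigma$ when $\sigma$ is large. Consequently the set $\{\rho\le\rho(z)\}$ lies in $\{\sigma\ge\sigma(z)-C\}$, and $x\le C/(1+\sigma)$. So $x\,dA$ has density at most $CW$ in the coordinate $\zeta$.

Let $q_i$ be the restriction of $\frac32x$ to $\Omega_i\cap\{|\zeta|\le e^{|t|}\}$. The part which is cut off has mass $O(t^{-2})$ and $L^2$ norm $O(|t|^{-3/2})$, so it can be included in $q_0$. The local convergence follows from that of $g$ and $K$.
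\end{proof}

\section{Classification of ancient solutions}
For $t\in I$ let $P(t)=\{(p_i(t),\tau_i(t))\}$, where $\tau_i(t)$ is chosen so that $\hat g=\hat g_{P(t)}(t)$ and $g(t)$ agree at the point $p_i(t)$. The hyperbolic metric and the functions $|z_i|$ depend continuously on the punctures. Thus Proposition \ref{points} gives $\tau_i(t)=o(t)$.

\begin{lemma}\label{near}
$d(g(t),\hat g_{P(t)}(t))\to0$ as $t\to-\infty$ in $I$.
\end{lemma}
\begin{proof}
Let
$$
N(z)=\int G(z,\cdot)\big((K+1)dA-(\hat K+1)d\hat A\big),\qquad\psi=u-\hat u+N.
$$
Then $\Delta_0\psi=e^{2u}-e^{2\hat u}$. At a maximum of $\psi$ we have $u\le\hat u$, and so $\psi\le N$. At a minimum the reverse inequalities hold. Hence $d(g,\hat g)\le C\sup|\psi|\le C\sup|N|$, and it suffices to show that $N\to0$ uniformly.

The conclusions of Proposition \ref{sharp} hold also for $\hat g$, with the same limits. This follows from (\ref{Khat}) and the bound $\int_x^{1/4}dx'/\varphi_\eps\le C/(x+\eps)$ for $0\le x\le\frac14$, since the parameters $\eps$ of $\hat g$ are comparable to $1/|t|$. By (\ref{maxu}) and (\ref{dens}), the norms of $G(z,\cdot)$ in $L^2(dA)$ and $L^2(d\hat A)$ are $O(t)$. So $q_0$ and $\hat q_0$ contribute $o(1)$ to $N$.

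For $i\ge1$ let $\mu(\zeta)$ be the density of $q_i\,dA-\hat q_i\,d\hat A$. Since $W\log(2+|\zeta|)$ is integrable,
\begin{equation}\label{mu}
\int\mu=o(1/t),\qquad\int|\mu|\log(2+|\zeta|)\to0.
\end{equation}
The bounded part of $G$ therefore contributes $o(1)$. For $z$ in the coordinate disc we write
$$
\log|z-z'|=\log\big(r_i(1+|\zeta|)\big)+\log\frac{|\zeta-\zeta'|}{1+|\zeta|}.
$$
The first term is $O(t)$ and does not depend on $\zeta'$, so it contributes $o(1)$. The absolute value of the second is at most
$$
\log(1+|\zeta'|)+Y(\zeta,\zeta'),\qquad Y=\log\Big(1+\frac{1+|\zeta'|}{|\zeta-\zeta'|}\Big).
$$
The integral of $Y^2W(\zeta')$ in $\zeta'$ is bounded uniformly in $\zeta$. Hence $\int Y|\mu|\le C(\int|\mu|)^{1/2}$, and the lemma follows from (\ref{mu}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $t_n\to-\infty$ in $I$, and let $P_n=P(t_n)$ and $\tau_*^n=\min_i\tau_i(t_n)$. By Lemma \ref{near} and (\ref{close}), the numbers $d_n=d(g(t_n),g_{P_n}(t_n))$ tend to zero. By Lemma \ref{contr} and (\ref{close}) again,
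\begin{equation}\label{fin}
d(g(t),\hat g_{P_n}(t))\le d_n+C(\tau_*^n-t)^{-1/2},\qquad t_n\le t\le\tau_*^n-C_0.
\end{equation}
We claim that the numbers $\tau_i(t_n)$ are bounded.

Suppose that $\tau_*^n=\tau_1(t_n)\to-\infty$ along a subsequence. Choose $t\in I\cap[2\tau_*^n,\frac32\tau_*^n]$. Since $\tau_*^n=o(t_n)$, estimate (\ref{fin}) applies, and its right side tends to zero. By Proposition \ref{points}, the ball $B(p_1(t),e^t)$ has $g(t)$-area at least $4\pi-o(1)$. By (\ref{dens}), the ball of twice this radius has $\hat g_{P_n}(t)$-area at most $Ce^{2t+3(\tau_*^n-t)}\le Ce^{t/2}$. This contradicts (\ref{dual}).

So (\ref{fin}) holds at each fixed, very negative $t$. If $\tau_i(t_n)\to+\infty$, then a fixed amount of the area of $\hat g_{P_n}(t)$ concentrates at $p_i$. This contradicts (\ref{dual}) with a logarithmic cutoff, and the claim is proved.

Hence a subsequence of $P_n$ converges to a configuration $P$. For fixed $t$ we have $\hat g_{P_n}(t)\to\hat g_P(t)$ uniformly, and therefore in the distance $d$. Thus (\ref{fin}) gives $d(g(t),\hat g_P(t))\to0$ as $t\to-\infty$, and $g=g_P$. The configuration is unique by Theorem \ref{thm1}, and the limit of $A\cdot E$ is given by (\ref{quant}).
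\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $g(t)$ be any ancient solution on the sphere with $A=4\pi$, and define $\Psi$ as in Section 4. By the identity (\ref{ent}), the Mabuchi energy
$$
M=\int u\,dA-\frac12\int|\nabla\Psi|^2
$$
satisfies $M'=4\pi-E\le0$. Since $E$ is nonincreasing, we have $|t|(E(t)-4\pi)\le M(2t)-M(0)$ for $t<0$. By Jensen's inequality,
$$
M\le\int u\,dA\le4\pi\log\Big(\frac1{4\pi}\int e^{3u}dA_0\Big).
$$
So an exponential bound on the Bondi mass implies that $E$ is bounded, and Theorem \ref{thm2} applies.

Conversely, for $g_P$, Proposition \ref{points} and (\ref{maxu}) give $\log\int e^u\,dA=\frac32|t|+o(t)$ in $I$. The Bondi mass is nonincreasing (see \cite{Ch}) and $I$ has density one, so this holds for all $t\to-\infty$. Scaling to area $4\pi$ multiplies the rate by $(3k-2)^2/4$, and passing to retarded time divides it by $6m$. The resulting rate is $(3k-2)^2/(16m)$.
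\end{proof}

\begin{thebibliography}{99}
\bibitem{BM} H. Brezis and F. Merle, {\it Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991), 1223--1253.
\bibitem{Ca} E. Calabi, {\it Extremal K\"ahler metrics}, Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton, 1982, 259--290.
\bibitem{CC} E. Calabi and X. X. Chen, {\it The space of K\"ahler metrics II}, J. Differential Geom. 61 (2002), 173--193.
\bibitem{C1} X. X. Chen, {\it Weak limits of Riemannian metrics in surfaces with integral curvature bound}, Calc. Var. Partial Differential Equations 6 (1998), 189--226.
\bibitem{C2} X. X. Chen, {\it Extremal Hermitian metrics on Riemann surfaces}, Calc. Var. Partial Differential Equations 8 (1999), 191--232.
\bibitem{C3} X. X. Chen, {\it Calabi flow in Riemann surfaces revisited: a new point of view}, Internat. Math. Res. Notices (2001), 275--297.
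\bibitem{Ch} P. T. Chru\'sciel, {\it Semi-global existence and convergence of solutions of the Robinson--Trautman (2-dimensional Calabi) equation}, Comm. Math. Phys. 137 (1991), 289--313.
\bibitem{Da} T. Darvas, {\it The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015), 182--219.
\bibitem{DHS} P. Daskalopoulos, R. Hamilton and N. Sesum, {\it Classification of ancient compact solutions to the Ricci flow on surfaces}, J. Differential Geom. 91 (2012), 171--214.
\bibitem{DPS} P. Daskalopoulos, M. del Pino and N. Sesum, {\it Type II ancient compact solutions to the Yamabe flow}, J. Reine Angew. Math. 738 (2018), 1--71.
\bibitem{Fi} F. Fiala, {\it Le probl\`eme des isop\'erim\`etres sur les surfaces ouvertes \`a courbure positive}, Comment. Math. Helv. 13 (1941), 293--346.
\bibitem{Ha} P. Hartman, {\it Geodesic parallel coordinates in the large}, Amer. J. Math. 86 (1964), 705--727.
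\bibitem{NZ} Y. Ni and M. Zhu, {\it One dimensional conformal metric flow II}, arXiv preprint, 2007.
\bibitem{RT} I. Robinson and A. Trautman, {\it Some spherical gravitational waves in general relativity}, Proc. Roy. Soc. London Ser. A 265 (1962), 463--473.
\bibitem{SST} K. Shiohama, T. Shioya and M. Tanaka, {\it The Geometry of Total Curvature on Complete Open Surfaces}, Cambridge University Press, 2003.
\bibitem{St} M. Struwe, {\it Curvature flows on surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 1 (2002), 247--274.
\bibitem{Sz} G. Sz\'ekelyhidi, {\it The Calabi functional on a ruled surface}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 42 (2009), 837--856.
\bibitem{Tod} K. P. Tod, {\it Analogues of the past horizon in the Robinson--Trautman metrics}, Classical Quantum Gravity 6 (1989), 1159--1163.
\bibitem{To} P. Topping, {\it Mean curvature flow and geometric inequalities}, J. Reine Angew. Math. 503 (1998), 47--61.
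\bibitem{WZ} G. Wang and X. Zhu, {\it Extremal Hermitian metrics on Riemann surfaces with singularities}, Duke Math. J. 104 (2000), 181--210.
\end{thebibliography}
\end{document}
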